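\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}

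\title{Moduli of curves, Calabi--Yau periods, and limit Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The moduli spaces of curves of genus three, four and six admit birational period maps defined by $K3$ surfaces. In this paper, we bound from below the Hodge type of any period map that is defined on the whole stack $\M_g$. We prove that a non-constant irreducible variation of Hodge structure on $\M_g$, of any rank, has level at least $g-1$ or top Hodge number at least $g-1$. Consequently, every family of Calabi--Yau manifolds of dimension less than $g$ over $\M_g$ is isotrivial. Moreover, for $g\geq 4$, a bounded symmetric domain receiving a non-constant period map from $\M_g$ has rank at least $g$. Both consequences are sharp, and for $g\geq 5$ the rank equals $g$ only for the Torelli map.
\end{abstract}

\maketitle

\section{Introduction}

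In \cite{Gol18}, Goluboff studies the birational period map
\[
\varphi:\M_6\dashrightarrow D/\Gamma
\]
of Artebani and Kond\=o \cite{AK11}. It sends a general curve to the $K3$ double cover of its quintic del Pezzo surface. The map has two defects. It is undefined on special curves, and Goluboff uses stable pairs to resolve it there. It also has non-trivial monodromy around the divisor where the del Pezzo surface is singular, and no modification in codimension two removes this.

The goal of this paper is to decide whether a period map of this kind can be free of such defects, in any genus. We show that it cannot. More generally, we determine how far one must go beyond $K3$ surfaces before a period map exists on the stack $\M_g$: Calabi--Yau manifolds of dimension $g$ are needed.

There are few known examples of period maps for curves with small targets. Kond\=o constructs birational maps to ball quotients in genus three \cite{Kon00} and genus four \cite{Kon02}, and Hyeon and Lee \cite{HL10} place the first of these in the Hassett--Keel program. Deroin and March\'e \cite{DM22} uniformize several spaces of pointed curves of genus at most two by balls, using the Fibonacci quantum representation. Godfard \cite{God24} shows that this representation carries a Hodge structure in every genus.

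In the opposite direction, Farb \cite{Far21} proves that for $g\geq3$ the Torelli map is the only non-constant orbifold map $\M_g\to\mathcal A_n$ with $n\leq g$. Zhong \cite{Zho26} treats certain finite covers, and Morris \cite{Mor26} studies families of abelian varieties over $\M_{g,n}$. Linear representations of the mapping class group are classified up to dimension $3g-3$ in \cite{KSZZ25}; see \cite{Bre26} for larger dimensions and \cite{LL24} for related Hodge-theoretic bounds. The results on representations require an upper bound on the rank of the local system. We make no assumption on the rank, nor on integrality or discreteness of the monodromy. Our bounds involve only the following two numbers.

\begin{definition}
A \emph{variation} is a polarizable complex variation of Hodge structure $\V$. We number its Hodge filtration
\[
0\neq F^\ell\subset\dots\subset F^1\subsetneq F^0=\V\otimes\OO,\qquad F^{\ell+1}=0,
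\]
and call $\ell=\ell(\V)$ the \emph{level} and $h=h(\V)=\rk F^\ell$ the \emph{top Hodge number}. A \emph{twisted variation on $\M_g$} is a variation on the stack $\M_g^{(r)}$ of smooth curves with an $r$th root of the Hodge line $\lambda$, for some $r\geq1$.
\end{definition}

Twisting allows projective monodromy, and $r=1$ is the usual case. An irreducible variation has constant period map exactly when $\ell=0$. We write $\HH$ for the first cohomology of the universal curve.

Our main result is as follows.

\begin{theorem}\label{main}
Let $g\geq3$, and let $\V$ be an irreducible twisted variation on $\M_g$ with level $\ell\geq1$ and top Hodge number $h$.
\begin{enumerate}
\item Either $\ell\geq g-1$ or $h\geq g-1$.
\item If $F^\ell$ and $F^0/F^1$ both have rank one, then $\ell\geq g$.
\item If $\ell=1$ and $h<3g-3$, then $\V\cong\HH$. The same holds for $\ell=1$ and any $h$ if the local monodromy around the divisor of irreducible nodal curves is unipotent.
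\end{enumerate}
\end{theorem}

The bounds on $\ell$ are optimal. The Fibonacci variation has $h=1$ and $\ell=g-1$, and the primitive middle cohomology of the Jacobian attains (2). The bound on $h$ in (1) is within one of optimal, as $\HH$ shows. See Table~\ref{table}.

Variations extend across subsets of codimension two \cite{Gri70}. The theorem therefore holds on every open substack $\mathcal U\subset\M_g$ whose complement has codimension at least two. We call such a substack \emph{big}; the non-special curves of genus six form one. There are three geometric consequences.

\begin{corollary}\label{cy}
Let $g\geq3$. A smooth projective family over a big open substack of $\M_g$, whose fibers are connected of dimension less than $g$ and have trivial canonical bundle, is isotrivial. In particular, this holds for families of $K3$ surfaces.
\end{corollary}

\begin{corollary}\label{domains}
Let $g\geq4$, let $D$ be an irreducible bounded symmetric domain, and let $f$ be a non-constant holomorphic map from Teichm\"uller space to $D$ that is equivariant for a homomorphism $\Mod_g\to\Aut(D)$. Then $\rk D\geq g$, so $D$ is of type $\mathrm I_{n,n'}$ with $n\leq n'$, $\mathrm{II}_n$ or $\mathrm{III}_n$.

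If $n<3g-3$, then $f$ is the Torelli map followed by a totally geodesic embedding of Siegel space. In particular, this is so if $g\geq5$ and $\rk D=g$.
\end{corollary}

\begin{corollary}\label{branch}
Let $g\geq4$, and let $\varphi:\M_g\dashrightarrow D/\Gamma$ be a dominant rational map to an arithmetic quotient of an irreducible domain of rank less than $g$, such as a ball or a domain of type $\mathrm{IV}$. Then $\varphi$ sends some prime divisor of $\M_g$ into the branch locus of $D\to D/\Gamma$ or into the Baily--Borel boundary.
\end{corollary}

The proof of Theorem~\ref{main} has three steps.
\begin{enumerate}
\item The determinant of $F^\ell$ is nef on $\Mb_g$. By the inequalities of Gibney, Keel and Morrison \cite{GKM02}, the limit Hodge structure must vary on each of $g$ handles or on each of $g-1$ four-holed spheres.
\item If $h$ is small, arguments modeled on Fisher's inequality show that these pieces all act on the same summand of the limit. Their levels then add up.
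\item For $\ell=1$, a degree count on $\PP^1$ excludes the spheres, and a degree count on $\Mb_{1,1}$ recovers $\HH$.
\end{enumerate}
The use of disjoint subsurfaces to bound actions of mapping class groups is familiar from work of Bridson \cite{Bri10}. Hodge-theoretic classes on boundary strata are computed for modular functors in \cite{DM22,God24}. Limit Hodge structures are also used in \cite{Mor26}. For variations that come from abelian schemes, part (3) may overlap with that paper, and we claim no priority in that case.

We remark that Corollary~\ref{branch} does not say for which $g$ a ramified birational period map exists. We do not settle that question.

Section 2 describes the boundary strata that we use. Section 3 recalls limit Hodge structures and carries out the two degree counts. Section 4 proves Theorem~\ref{main}. Section 5 deduces the corollaries and gives the extremal examples.

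\section{Geometry of boundary strata}

Throughout, $\Sigma$ is a closed oriented surface of genus $g\geq3$, and curves on it are simple, closed and essential. We use \cite{FM12} for standard facts on mapping class groups.

\subsection{Spheres and handles}
A \emph{sphere} is a four-holed sphere embedded in $\Sigma$ with essential, pairwise non-isotopic boundary curves. It is \emph{non-separating} if its complement is connected. A \emph{handle} is an embedded one-holed torus, and a \emph{piece} is a sphere or a handle.

Pinch the boundary of a piece $Y$, fix a stable curve on the complement, and vary the curve on $Y$. This gives a complete curve $C_Y\subset\Mb_g$. The class $\lambda$ has degree zero on $C_Y$ for a sphere and positive degree for a handle.

\begin{lemma}\label{nef}
Let $L\in H^2(\Mb_g,\Q)$ be nef and non-zero. Then either $L\cdot C_Y>0$ for every non-separating sphere $Y$, or $L$ is a positive multiple of $\lambda$.
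\end{lemma}

\begin{proof}
Write $L=a\lambda-\sum_{i\geq0}b_i\delta_i$ \cite{AC98}. By \cite[Theorem 2.1]{GKM02}, its degree is $b_0$ for a non-separating sphere, while other spheres give $b_i\geq0$ and $2b_0-b_i\geq0$ for $1\leq i\leq g/2$. So if $b_0=0$, every $b_i$ vanishes.
\end{proof}

\subsection{Decompositions}\label{graphs}
Put $n=g-1$. A connected $4$-regular graph on $n$ vertices, with multiple edges allowed but no loops, is dual to a decomposition of $\Sigma$ into $n$ spheres. These are non-separating if the graph has no cut vertex.

Let two non-separating spheres have disjoint interiors, and suppose that the complement of their union is connected. We call them \emph{adjacent} if they share exactly one boundary curve and \emph{distant} if they share none. By the classification of surfaces, $\Mod_g$ acts transitively on adjacent pairs and on distant pairs. It also acts transitively on pairs of disjoint handles, and on pairs of disjoint curves with connected complement.

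One decomposition will be used repeatedly. The $2n$-gon together with its $n$ long diagonals is a trivalent graph that stays connected after deleting any two edges. It gives a pants decomposition $\Theta_*$ by $3g-3$ curves, any two of which have connected complement. Omitting the curves dual to the diagonals leaves a decomposition into $n$ non-separating spheres, which we call the \emph{necklace}.

We need two lemmas on finite sets. The first is Fisher's inequality.

\begin{lemma}\label{fisher}
Let $B_1,\dots,B_k$ be subsets of a set with fewer than $k$ elements. If $|B_i|=d$ and $|B_i\cap B_j|=d'$ for all $i\neq j$, then all the $B_i$ are equal.
\end{lemma}

\begin{proof}
The characteristic vectors have Gram matrix $(d-d')I+d'J$, where $J$ is the all-ones matrix. They are linearly dependent, so $d=d'$.
\end{proof}

For $n\geq7$ and $e\in\{2,3\}$, let $G_e$ be the graph on $\Z/n$ in which $i$ is joined to $i\pm1$ and $i\pm e$. It is simple and $4$-regular, and it stays connected after deleting any two vertices.

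\begin{lemma}\label{circulant}
Let $n\geq7$. Suppose that for each of $G_2$ and $G_3$ we are given subsets $B_i$, indexed by the vertices, of a set with fewer than $n$ elements. Suppose that for both graphs $|B_i|=d>0$, and that for $i\neq j$ the number $|B_i\cap B_j|$ is $d'$ if $i,j$ are joined and $d''$ otherwise. Then $d=d'=d''$.
\end{lemma}

\begin{proof}
Put $p=d-d''$ and $q=d'-d''$. The Gram matrix for $G_e$ is $pI+qA_e+d''J$, where $A_e$ is the adjacency matrix. It is positive semidefinite and singular. The all-ones vector is an eigenvector with positive eigenvalue, and the remaining eigenvalues are
\[
p+q\mu_{e,j},\qquad \mu_{e,j}=2\cos\frac{2\pi j}{n}+2\cos\frac{2\pi ej}{n},\qquad 0<j<n .
\]
If $q=0$, then $p=0$ and we are done. Note that $\mu_{2,j}=4x^2+2x-2$, where $x=\cos(2\pi j/n)$.

Suppose $q<0$. Then the largest $\mu_{2,j}$ equals $-p/q$, so it is rational. Since $n\geq7$, this maximum is attained only at $j=\pm1$. But rationality gives $\mu_{2,j}=\mu_{2,1}$ for every $j$ prime to $n$, and there are more than two such residues. This is a contradiction.

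Suppose $q>0$. Then the smallest $\mu_{2,j}$ equals $-p/q$. It is a rational algebraic integer and is at least $-9/4$, so $p\leq2q$. For $j=\lfloor n/2\rfloor$, the number $\mu_{3,j}$ is $-4$ if $n$ is even and is $-2\cos(\pi/n)-2\cos(3\pi/n)<-2$ if $n$ is odd. Hence $p+q\mu_{3,j}<0$, again a contradiction.
\end{proof}

\subsection{Dehn twists}\label{twists}
The group $\Pi=\pi_1(\M_g^{(r)})$ is a central extension of $\Mod_g$ by $\mu_r$. Since $\lambda$ extends over $\Mb_g$, a small loop around a boundary branch has a canonical lift. This lifts each Dehn twist $T_c$ to an element $\tau_c\in\Pi$, compatibly with conjugation.

For a surface $Y$ with boundary, let $\vec M(Y)$ be the moduli space of smooth curves of the same genus, with one marked point and non-zero tangent vector for each boundary component. It is a smooth quasi-projective variety with fundamental group $\Mod(Y)$.

For a piece $Y$, the bundle $\lambda$ is canonically trivial on $\vec M(Y)$. In genus one the tangent vector gives the trivialization, which extends over the nodal curve and turns once when the vector does. We obtain a homomorphism $\Mod(Y)\to\Pi$. It sends each $T_c$ to $\tau_c$, except that the boundary twist of a handle acquires a generator $\zeta$ of $\mu_r$. The lantern and chain relations therefore become (compare \cite{Ger96})
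\begin{align}
\tau_x\tau_y\tau_z&=\tau_a\tau_b\tau_c\tau_d, \label{lantern}\\
(\tau_a\tau_b)^6&=\tau_s\zeta. \label{chain}
\end{align}
In \eqref{lantern}, $a,b,c,d$ bound a sphere and $x,y,z$ are its three standard \emph{inner} curves. In \eqref{chain}, $s$ bounds a handle containing two curves $a,b$ that meet once.

The following is well known for $\Mod_g$; see \cite{AS16}.

\begin{lemma}
Each $\tau_c$ is quasi-unipotent in every finite-dimensional complex representation of $\Pi$.
\end{lemma}

\begin{proof}
Some component of $\Sigma$ cut along $c$ has genus at least two, so its mapping class group has finite abelianization. The corresponding subgroup of $\Pi$ also has finite abelianization, and $\tau_c$ lies in its center. Take the determinant of this subgroup on each generalized eigenspace of $\tau_c$.
\end{proof}

\section{Limits of Hodge structures}

We use two standard facts about variations on smooth quasi-projective varieties. They hold equally on the orbifolds below.

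\begin{enumerate}
\item[(H1)] Every variation is a direct sum of variations whose local systems are irreducible. An irreducible local system carries at most one variation, up to renumbering \cite[\S1]{Del87}.
\item[(H2)] Let $\A$ be an irreducible variation on a punctured curve with unipotent local monodromy. The graded Higgs bundle of its canonical extension has degree zero, and every proper non-zero Higgs subbundle has negative degree \cite{Sim90}.
\end{enumerate}

By (H1), an irreducible variation on a product is an external tensor product of irreducible variations, and its level is the sum of their levels. By (H2), if $\ell(\A)>0$, then non-zero quotients of the top Hodge bundle have positive degree, and non-zero subbundles of the bottom one have negative degree. A variation of level zero is unitary.

From now on, $\V$ is as in Theorem~\ref{main}, and $V$ is its monodromy representation. Write the Jordan decomposition of $\tau_c$ on $V$ as $S_c\exp N_c$. Choose $m$ such that $S_c^m=1$ for all $c$. Let $\Mb$ be the orbifold obtained by extending $\M_g^{(r)}$ over $\Mb_g$ and adjoining an $m$th root of each node-smoothing parameter.

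By \cite{Sch73}, the Hodge bundles extend to subbundles of the canonical extension on $\Mb$; we still denote them by $F^p$. Where $c$ is pinched, $S_c$ acts on the fibers through the isotropy group and preserves $F^\bullet$, while $N_c$ acts through the residue. The multiplicities of the joint eigenvalues of the $S_c$ on $F^p$ are constant along each closed stratum.

Where exactly the multicurve $\Theta$ is pinched, the fiber carries a limit mixed Hodge structure. Its weight filtration $W_\bullet$ is that of $N_\Theta=\sum_{c\in\Theta}N_c$, and each $N_c$ is a morphism of type $(-1,-1)$ \cite{Sch73,CK82,CKS86}. These results are stated for real variations, and we apply them to $\V\oplus\overline\V$. The limits form a variation of mixed Hodge structure on $\prod_Z\vec M(Z)$, where $Z$ runs over the components of $\Sigma$ cut along $\Theta$. Its monodromy is the restriction of $V$, and its graded pieces are polarizable. In the twisted case, a root of $\lambda$ is understood on the factors of genus at least two.

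\begin{lemma}\label{rank}
For all $j$ and $p$, the rank of $N_\Theta^j$ on $F^p$ is constant along the closed stratum where $\Theta$ is pinched.
\end{lemma}

\begin{proof}
At each point, strictness of morphisms gives $N_\Theta^jF^p=\im N_\Theta^j\cap F^{p-j}$. The dimension of the left side is lower semicontinuous. The right side is an intersection of two subbundles, so its dimension is upper semicontinuous.
\end{proof}

These ranks determine the dimensions of the spaces $F^p\cap W_k$. So $F^\bullet$ induces a filtration of $\Gr^W$ by subbundles along the whole closed stratum, and this is the canonical extension of the graded limit variation.

\begin{definition}
Let $Y_1,\dots,Y_k$ be pieces with disjoint interiors. Choose a multicurve $\Theta$ having them among its complementary components, and fix a point in each remaining factor $\vec M(Z)$. The \emph{constituents} of $\V$ along $(Y_1,\dots,Y_k)$ are the Jordan--H\"older factors of the resulting variation of mixed Hodge structure on $\prod_i\vec M(Y_i)$. They are counted with multiplicity and keep the Hodge degrees of $\V$.

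Write a constituent as $\K=\A_1\boxtimes\dots\boxtimes\A_k$. We call it a \emph{top constituent} if $F^\ell\K\neq0$, and say that it is \emph{active} on $Y_i$ if $\ell(\A_i)>0$.
\end{definition}

All Hodge degrees lie between $0$ and $\ell$. Therefore
\begin{equation}\label{budget}
\sum_{\K\ \mathrm{top}}h(\K)=h,\qquad\qquad \sum_i\ell(\A_i)\leq\ell\quad\text{for each }\K .
\end{equation}

\begin{lemma}\label{independent}
The constituents do not depend on $\Theta$ or on the fixed points.
\end{lemma}

\begin{proof}
Let $\Theta_0=\bigcup_i\partial Y_i$. By (H1), the graded limit for $\Theta_0$ is a sum of terms $\K\boxtimes\K'$, where $\K$ is irreducible on $\prod_i\vec M(Y_i)$ and $\K'$ lives on the remaining factors. For $\Theta\supset\Theta_0$, the weight filtration of $N_{\Theta_0}$ filters the limit by subvariations. Its graded object is the sum of the tensor products of each $\K$ with a fiber, or a limit fiber, of $\K'$. The constituents are thus copies of the $\K$, with shifts and multiplicities given by the ranks of the bundles $\Gr_F^p\K'$. These ranks are constant.
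\end{proof}

Form a set with $h$ elements by listing each top constituent $\K$ exactly $h(\K)$ times. Let $B(Y_i)$ be the subset of those active on $Y_i$. By Lemma~\ref{independent}, the number $|B(Y_i)|$ depends only on the $\Mod_g$-orbit of $Y_i$, and $|B(Y_i)\cap B(Y_j)|$ depends only on the orbit of the pair.

\begin{proposition}\label{cases}
One of the following holds.
\begin{enumerate}
\item[(S)] $B(Y)\neq\emptyset$ for every non-separating sphere $Y$.
\item[(T)] $B(Y)\neq\emptyset$ for every handle $Y$, and $B(Y)=\emptyset$ for every sphere $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L=c_1(F^\ell)\in H^2(\Mb,\Q)=H^2(\Mb_g,\Q)$. On a complete curve in $\Mb$, the degree of $L$ is the degree of $F^\ell$ in the graded limit variation for the stratum containing the generic point of the curve. By (H1) and (H2) it is non-negative, and it vanishes exactly when every summand with $F^\ell\neq0$ has level zero. So $L$ is nef, and $L\cdot C_Y>0$ if and only if $B(Y)\neq\emptyset$.

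Since $\V$ is irreducible of positive level, $F^\ell$ is not flat along a general curve. Hence $L\neq0$, and Lemma~\ref{nef} applies.
\end{proof}

We end this section with the two degree counts. In both, $\A$ is an irreducible variation of level one with quasi-unipotent local monodromy. We say that $\A$ is \emph{untwisted on top} if, at every puncture, the semisimple part of the monodromy acts trivially on the limit of $F^1$. Nothing is assumed about its action on $F^0/F^1$.

\begin{lemma}\label{sphere}
No such $\A$ on $\PP^1\setminus\{0,1,\infty\}$ is untwisted on top.
\end{lemma}

\begin{proof}
Let $\pi:P\to\PP^1$ be an orbifold on which the local monodromy is unipotent. Let $E^1,E^0$ be the extended graded Hodge bundles. The logarithmic cotangent bundle of $P$ is $\pi^*\OO(1)$, so the Higgs field is a non-zero map $E^1\to E^0\otimes\pi^*\OO(1)$.

If $\A$ is untwisted on top, then $E^1$ descends to $\PP^1$. Thus $E^1=\bigoplus\pi^*\OO(k_i)$, and $k_i\geq1$ by (H2). The Higgs field is non-zero on some summand, so $E^0$ has a line subbundle of degree at least $k_i-1\geq0$. This contradicts (H2).
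\end{proof}

\begin{lemma}\label{torus}
If such an $\A$ on $\M_{1,1}$ is untwisted on top, then its monodromy is the standard representation of $\mathrm{SL}_2(\Z)$.
\end{lemma}

\begin{proof}
Define $\pi:P\to\Mb_{1,1}$ and $E^1,E^0$ as before. The logarithmic cotangent bundle is $\pi^*\lambda^2$. Every vector bundle on $\Mb_{1,1}$ is a sum of powers of $\lambda$, since a reflexive graded module over the polynomial ring $\C[E_4,E_6]$ is free. So $E^1=\bigoplus\pi^*\lambda^{k_i}$ with $k_i\geq1$.

Choose a summand $\pi^*\lambda^k$ on which the Higgs field is non-zero, and let $Q\subset E^0$ be the saturation of the image of $\pi^*\lambda^{k-2}$. Then $\pi^*\lambda^k\oplus Q$ is a Higgs subbundle of degree at least $(2k-2)\deg\lambda\geq0$. By (H2) it is the whole bundle, $k=1$, and $Q=\pi^*\lambda^{-1}$.

Hence $\A$ has rank two and unipotent local monodromy. The two standard generators of $\mathrm{SL}_2(\Z)$ act unipotently with no common eigenvector, so in some basis they are $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$. The braid relation gives $t=-1$.
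\end{proof}

\section{Proof of main result: bounding $\ell$ and $h$}

We first control the eigenvalues of Dehn twists on $F^\ell$. We then prove the three parts of Theorem~\ref{main} in order.

\subsection{Eigenvalues on the top Hodge bundle}
Consider the condition
\begin{equation}\tag{U}\label{U}
S_c=1\ \text{ on } F^\ell\ \text{ wherever a non-separating curve $c$ is pinched.}
\end{equation}
It is enough to check \eqref{U} for one curve at one point.

\begin{proposition}\label{eigen}
If $h<3g-3$ and $\ell<g-1$, then \eqref{U} holds.
\end{proposition}

\begin{proof}
Pinch the pants decomposition $\Theta_*$ of Subsection~\ref{graphs}, and choose a basis of $F^\ell$ that diagonalizes all $S_c$ for $c\in\Theta_*$. Fix $\xi\in\C$, and let $B_c$ be the set of basis vectors on which $S_c=\xi$. All pairs of curves in $\Theta_*$ lie in one $\Mod_g$-orbit, and joint multiplicities are constant along closed strata. So $|B_c|$ and $|B_c\cap B_{c'}|$ are constant. By Lemma~\ref{fisher}, the $B_c$ are all equal. As $\xi$ is arbitrary, we conclude:
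\begin{equation}\label{same}
S_c=S_{c'}\ \text{on $F^\ell$ wherever two curves $c,c'$ with connected complement are pinched.}
\end{equation}

Now let $\K=\A_1\boxtimes\dots\boxtimes\A_{g-1}$ be a top constituent along the necklace $(Y_1,\dots,Y_{g-1})$. The twists about the curves of the necklace act on $\K$ by scalars. By \eqref{same} these scalars all have the same value $\xi$. Since $\ell<g-1$, some $\A_i$ has level zero.

Let $x$ be an inner curve of $Y_i$ and let $a$ be a boundary curve of $Y_i$. The complement of $x\cup a$ is connected. Pinch $x$ as well and apply \eqref{same}. Since all of $\A_i$ contributes to $F^\ell\K$, the only eigenvalue of $\tau_x$ on $\A_i$ is $\xi$. As $\A_i$ is unitary, $\tau_x$ acts on it as the scalar $\xi$. The lantern relation \eqref{lantern} now reads $\xi^3=\xi^4$. So $\xi=1$ for every top constituent, which is \eqref{U}.
\end{proof}

\begin{proposition}\label{notone}
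Assume \eqref{U}. If a top constituent is active on a non-separating sphere, then the corresponding factor has level at least two.
\end{proposition}

\begin{proof}
The four boundary twists act on the factor by scalars, which equal $1$ by \eqref{U}. So the factor descends to $\M_{0,4}$. If it had level one, it would be untwisted on top, because the inner curves are non-separating. Lemma~\ref{sphere} excludes this.
\end{proof}

\subsection{Proof of part (1)}
Put $n=g-1$, and suppose that $h<n$ and $\ell<n$.

In case (T) of Proposition~\ref{cases}, take $g$ disjoint handles $Y_i$. The sets $B(Y_i)$ are non-empty, and they are all equal by Lemma~\ref{fisher}. So one constituent is active on all $g$ handles, which contradicts \eqref{budget}.

Now assume (S). Let $d>0$ be the value of $|B(Y)|$ for a non-separating sphere. Let $d'$ and $d''$ be the values of $|B(Y)\cap B(Y')|$ for adjacent and distant pairs, when such pairs exist. By Propositions~\ref{eigen} and \ref{notone}, a top constituent is active on at most $\ell/2$ members of any decomposition into non-separating spheres. We obtain a contradiction for each $n$.

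\begin{enumerate}
\item \emph{$n\geq7$.} Apply Lemma~\ref{circulant} to the decompositions dual to $G_2$ and $G_3$. It gives $d=d'=d''$, so a top constituent is active on all $n$ spheres.

\item \emph{$n=6$.} A top constituent is active on at most two spheres. Take the decomposition dual to the edge graph of the octahedron. Its twelve adjacent pairs give twelve disjoint sets of size $d'$, and $h\leq5$, so $d'=0$. There are then $6(d-d'')$ elements lying in exactly one $B(Y_i)$, so $d=d''$. Now take the edge graph of a triangular prism, with the three edges between the triangles doubled. In this decomposition each sphere is distant from two others. Since $d=d''$, a top constituent is active on three spheres.

\item \emph{$n=5$.} In the decomposition dual to the complete graph, all pairs are adjacent. By Lemma~\ref{fisher}, a top constituent is active on all five spheres.

\item \emph{$n\leq4$.} A top constituent is active on at most one sphere of the necklace. The $n$ non-empty sets $B(Y_i)$ are then disjoint, so $h\geq n$. \qed
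\end{enumerate}

\subsection{Proof of part (2)}
By part (1), we need only exclude $\ell=g-1$. As $h=1$, there is a single top constituent along any collection of pieces. Case (T) would give $\ell\geq g$, so we are in case (S).

Let $\K=\A_1\boxtimes\dots\boxtimes\A_{g-1}$ be the top constituent along the necklace. By \eqref{budget}, each $\A_i$ has level exactly one, and $\K$ has a non-zero part of Hodge degree $0$. Since $F^\ell$ and $F^0/F^1$ have rank one, each $\A_i$ has rank two.

For non-separating $c$, the operator $S_c$ acts on the line bundles $F^\ell$ and $F^0/F^1$ by two constants that do not depend on $c$. They are equal, because the twist about a curve $a$ of the necklace is a scalar on $\K$. So for each inner curve $x$ of $Y_1$, the operator $S_x$ is a scalar on $\A_1$. Since $\A_1$ is irreducible, $N_x\neq0$ on $\A_1$ for some such $x$.

By strictness, $N_x$ is non-zero on the limit of the top Hodge line of $\A_1$. Hence $N_x$ is non-zero on $F^\ell$ at a point where $x$ is pinched. By Lemma~\ref{rank}, the same holds for every non-separating curve at every point where it is pinched. In particular, $N_aF^\ell\neq0$ along the necklace stratum.

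Thus the quotient variation $V/\ker N_a$ has $F^\ell\neq0$, and $\K$ must be one of its constituents. However, strictness gives $N_aF^1=\im N_a$. So $V/\ker N_a$ has no part of Hodge degree $0$, a contradiction. \qed

\subsection{Proof of part (3)}
Here $\ell=1<g-1$. Condition \eqref{U} holds under either hypothesis: it follows from Proposition~\ref{eigen} in the first case and is immediate in the second. By Proposition~\ref{notone}, we are in case (T). The following three propositions, stated under these assumptions, complete the proof.

\begin{proposition}\label{untwist}
If $s$ bounds a handle, then $S_s=1$ on $F^1$. Moreover, $V$ is a representation of $\Mod_g$.
\end{proposition}

\begin{proof}
As $g\geq3$, there is a sphere having $s$ as a boundary curve, in which the other six curves of the lantern relation are non-separating. By (T), its top constituents are unitary. These six twists act trivially on them by \eqref{U}, so $\tau_s$ does too by \eqref{lantern}. This is the first claim.

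Take a top constituent along two disjoint handles. Since $\ell=1$, one of its two factors has level zero. For that handle, the twists $\tau_a,\tau_b,\tau_s$ in \eqref{chain} all act trivially on the constituent. Hence so does $\zeta$. As $\zeta$ is a scalar on $V$, it acts trivially on $V$.
\end{proof}

\begin{proposition}\label{vector}
Let $Y$ be a handle. There is a $\Mod(Y)$-equivariant embedding $\iota:H_1(Y,\C)\to V$. For each oriented non-separating curve $a\subset Y$, the vector $\iota[a]$ is fixed by the stabilizer of the oriented curve $a$ in $\Mod_g$.
\end{proposition}

\begin{proof}
By (T), some top constituent along $Y$ has level one. By Proposition~\ref{untwist} it descends to $\M_{1,1}$. By \eqref{U} and Lemma~\ref{torus}, it is $H_1(Y,\C)$. We must show that this subquotient of $V$ is a subrepresentation.

Let $s=\partial Y$. Since $\ell=1$, we have $N_s^2=0$, and the weight filtration is $\im N_s\subset\ker N_s\subset V$. The quotient $V/\ker N_s$ lies entirely in Hodge degree $1$. It is therefore unitary, and $\Mod(Y)$ acts trivially on it by \eqref{U}. The isomorphic representation $\im N_s$ is also trivial.

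Let $a,b\subset Y$ meet once. The element $(T_aT_b)^3$ is central in $\Mod(Y)$ and acts as $-1$ on $H_1(Y,\C)$. Its generalized $(-1)$-eigenspace in $V$ is isomorphic to the one in $\ker N_s/\im N_s$. The latter is semisimple by (H1). This gives $\iota$.

The vector $\iota[a]=\pm N_a\iota[b]$ lies in $\im N_a$, which is isomorphic to $V/\ker N_a$ as a representation of the stabilizer of $a$. Pinch $a$ alone. As above, $V/\ker N_a$ lies in Hodge degree $1$ and is unitary. If $c$ is a non-separating curve disjoint from $a$, then pinching $c$ as well and applying \eqref{U} shows that $T_c$ acts trivially on it. Since $g\geq3$, these twists generate the stabilizer of the oriented curve $a$.
\end{proof}

\begin{proposition}
There is an isomorphism $\V\cong\HH$.
\end{proposition}

\begin{proof}
By Proposition~\ref{vector}, the rule $v_{\phi(a)}=\phi\cdot\iota[a]$, for $\phi\in\Mod_g$, defines a non-zero vector $v_c$ for every oriented non-separating curve $c$. For $c\subset Y$ we have $v_c=\iota[c]$. It follows that
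\begin{equation}\label{transvection}
T_c\,v_{c'}=v_{c'}+\langle c,c'\rangle v_c
\end{equation}
whenever $c$ and $c'$ meet at most once, where $\langle\,,\rangle$ is the intersection pairing. Indeed, if they are disjoint, then $T_c$ stabilizes $c'$. If they meet once, they lie in a translate of $Y$.

Let $c_0,\dots,c_{2g}$ be the Humphries curves. They are non-separating, any two meet at most once, and their twists generate $\Mod_g$. By \eqref{transvection}, the span of the $v_{c_i}$ is invariant, so it is all of $V$.

Let the free group on $2g+1$ letters act on $R=\C^{2g+1}$ by the formulas \eqref{transvection}. Then $R$ surjects equivariantly onto both $V$ and $H_1(\Sigma,\C)$. The second map has one-dimensional kernel. As $V$ is irreducible of dimension at least two, it is the composition factor $H_1(\Sigma,\C)$ of $R$. By (H1), $\V\cong\HH$.
\end{proof}

\section{Obstructions to period maps via Hodge numbers}

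\subsection{Families with trivial canonical bundle}

\begin{proof}[Proof of Corollary~\ref{cy}]
Let $X$ be a fiber and $e=\dim X$. Contraction with a holomorphic volume form identifies $H^1(X,T_X)$ with $H^{e-1,1}(X)$. So if the family is not isotrivial, the line $H^{e,0}$ is not flat. The irreducible summand of $H^e$ containing this line has $h=1$ and $1\leq\ell\leq e$. By Theorem~\ref{main}(1), $\ell\geq g-1$. If $e<g$, then $\ell=e=g-1$, and the bottom Hodge bundle of the summand is the line $H^{0,e}$. This contradicts Theorem~\ref{main}(2).
\end{proof}

The same proof works after taking a root of $\lambda$. It therefore applies to the double covers attached to a family of smooth pairs $(X,C)$ with $C\in|-2K_X|$, which is the construction used in \cite{AK11,Gol18}.

\subsection{Bounded symmetric domains}

\begin{proof}[Proof of Corollary~\ref{domains}]
The group $\Mod_g$ is perfect, so it maps to the identity component of $\Aut(D)$. For $g\geq4$ we have $H_2(\Mod_g,\Z)=\Z$, and the universal central extension is the one defined by $\lambda$ \cite{FM12}. So for suitable $r$, the homomorphism lifts to a homomorphism from $\Pi$ to any given finite cover of this identity component. Homogeneous variations on $D$ thus pull back to twisted variations on $\M_g$.

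The domains of types $\mathrm{IV}_k$, $\mathrm V$ and $\mathrm{VI}$ carry homogeneous variations with Hodge numbers
\[
(1,k,1),\qquad(1,16,10),\qquad(1,27,27,1),
\]
and the top Hodge line embeds $D$ in projective space \cite{Gro94,SZ10}. Consider the irreducible summand of the pull-back that contains this line. It has $h=1$ and $1\leq\ell\leq3$, and its bottom Hodge number is one if $\ell=3$. For $g\geq4$ this contradicts parts (1) and (2) of Theorem~\ref{main}.

So $D$ is of type $\mathrm I_{n,n'}$, $\mathrm{II}_n$ or $\mathrm{III}_n$, with rank $n$, $\lfloor n/2\rfloor$ or $n$ respectively. If $n\geq3g-3$, the rank is at least $\lfloor(3g-3)/2\rfloor$. This is at least $g$, and it exceeds $g$ when $g\geq5$.

Suppose $n<3g-3$. The standard representation, or its dual, gives a variation of level one with $\rk F^1=n$. By Theorem~\ref{main}(3), its pull-back is an orthogonal sum $\HH^{\oplus k}\oplus\mathbb U$, where $k\geq1$ and $\mathbb U$ has flat Hodge filtration. Hence $f$ is the Torelli map followed by
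\[
j:F\longmapsto F^{\oplus k}\oplus F^1\mathbb U,
\]
a totally geodesic embedding of Siegel space in a domain of type $\mathrm I$.

For types $\mathrm{II}$ and $\mathrm{III}$, the domain $D$ is the totally geodesic subdomain of $\mathrm I_{n,n}$ consisting of the subspaces isotropic for a bilinear form. Isotropy of $j(F)$ is an algebraic condition on $F$. It holds on an orbit of $\mathrm{Sp}_{2g}(\Z)$, which is Zariski dense, so $j$ lands in $D$. In all cases $D$ contains Siegel space as a totally geodesic subspace, so $\rk D\geq g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{branch}]
Otherwise, $\varphi$ restricts to a morphism from a big open substack $\mathcal U$ to the complement of the branch locus in $D/\Gamma$. The preimage of $\mathcal U$ in Teichm\"uller space is simply connected, so $\varphi$ lifts to an equivariant map from this preimage to $D$. The lift extends over Teichm\"uller space by Hartogs' theorem, and its values stay in $D$ by the maximum principle. This contradicts Corollary~\ref{domains}.
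\end{proof}

\subsection{Extremal variations}

\begin{example}[\emph{Jacobians}]
The universal Jacobian is a non-isotrivial family of $g$-folds with trivial canonical bundle, and Siegel space has rank $g$. So Corollaries~\ref{cy} and \ref{domains} are sharp. The primitive part of $\bigwedge^g\HH$ shows that Theorem~\ref{main}(2) is sharp.
\end{example}

\begin{example}[\emph{The Fibonacci variation}]
The $\mathrm{SO}(3)$ quantum representation of level $5$ is an irreducible projective representation of $\Mod_g$ \cite{LW05}. By \cite{God24}, its non-unitary Galois conjugate is a twisted variation. Its Hodge numbers are computed there by the algebra with relation $y^2=vy+uv$: they are the coefficients of the component of $(2+y/u)^g$ along $1$ in the basis $1,y$. In the variable $t=v/u$, this component $P_g$ satisfies
\[
P_0=1,\qquad P_1=2,\qquad P_{g+1}=(t+4)(P_g-P_{g-1}).
\]
For $g\geq2$ it is monic of degree $g-1$, with constant term $2^g$. For instance, the Hodge numbers are $(1,6,8)$ in genus three and $(1,9,24,16)$ in genus four.

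Together with Theorem~\ref{main}(1), this shows that the least level of a non-constant irreducible twisted variation on $\M_g$ with $h=1$ is exactly $g-1$.
\end{example}

\begin{table}[ht]
\centering
\begin{tabular}{c c c c}
\hline\hline
Variation & $h$ & $\ell$ & $\rk F^0/F^1$\\
\hline
$\HH$ & $g$ & $1$ & $g$\\
Primitive part of $\bigwedge^g\HH$ & $1$ & $g$ & $1$\\
Fibonacci & $1$ & $g-1$ & $2^g$\\
\hline
\end{tabular}
\medskip
\caption{Extremal variations on $\M_g$.}
\label{table}
\end{table}

\end{document}
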